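\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\G{\mathbb G}
\def\E{\mathbb E}
\def\bbL{\mathbb L}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\bn{\mathbf n}
\def\sF{\mathsf F}
\def\one{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Infinite measure mixing for Lorentz gases without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every planar Lorentz gas with finite horizon and uniformly bounded geometry is mixing with respect to global observables, whatever the arrangement of the scatterers. The particle may be subject to a small potential, which need not decay at infinity. Both the collision map and the flow are covered. The local limit theorem used in earlier work is replaced by an energy estimate. The method also shows that every such gas is recurrent and that its mean square displacement is comparable to time.
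\end{abstract}

\maketitle

\section{Introduction}

In a spatially extended system, many observables of physical interest are not integrable. Instead they are bounded and have an average $\bar\Phi$ over large regions. Lenci \cite{L10} called such observables global and used them to define mixing in infinite measure. Informally, a map or a flow $G^t$ preserving a measure $\lambda$ is \emph{local global mixing} if
\begin{equation}\label{LG}
\lim_{t\to\infty}\int f\cdot\Phi\circ G^t\,d\lambda=\bar\Phi\int f\,d\lambda
\end{equation}
for all integrable $f$ and all global $\Phi$. It is \emph{global global mixing} if, once $t$ is large, the average of $\Phi_1\cdot\Phi_2\circ G^t$ over a very large region is close to $\bar\Phi_1\bar\Phi_2$. The strength of these statements depends on the regions used to define averages. We work with the classes $\G_U\subset\G_{AO}\subset\G_O$ of Dolgopyat and N\'andori \cite{DN}.

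In \cite{DN} both properties are derived from the local limit theorem, for systems which are periodic or close to periodic far from the origin. The hardest application there is to a periodic Lorentz gas in a small potential vanishing at infinity, for which \eqref{LG} is obtained on the smallest class $\G_U$.

Much less is known without a periodic model. Lenci \cite{L03,L06} proved that a recurrent gas is ergodic and that recurrence is topologically typical. Canestrari and Lenci \cite{CL} recently proved that a recurrent gas is K-mixing. This makes the integral in \eqref{LG} asymptotically independent of the shape of $f$, but does not identify a limit. They also note that recurrence is largely open \cite[Remark 4.5]{CL}. Mixing results for configurations built from aperiodic tilings are given in \cite{TZ}. According to the survey \cite[\S5.6.3]{DL}, diffusion in a non-periodic gas has been established only for local perturbations of periodic ones \cite{DSV}.

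We remove periodicity altogether. Our main result, Theorem \ref{ThMain}, applies to every planar finite horizon gas with uniform bounds on its geometry, in any sufficiently small potential. It gives local global mixing on the largest class $\G_O$, and global global mixing on $\G_{AO}$, which cannot be replaced by $\G_O$. It also gives recurrence and diffusive bounds for all moments of the displacement.

The main step is to write a local observable of zero mean as a sum of three localized terms: one with zero averages on stable manifolds, one with zero averages on unstable manifolds, and a coboundary. This combines Gordin's martingale method \cite{Go} with an analogue of the forward and backward decomposition of Lyons and Zheng \cite{LZ}. It yields a smoothing estimate of Kato's type \cite{K}, which plays the role of the energy inequality in Nash's theory of parabolic equations \cite{N}.

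The paper has an abstract part and an applied part. Section \ref{ScAbs} gives conditions implying recurrence and global mixing, and Section \ref{ScProofs} contains the proofs. Section \ref{ScPrel} collects the billiard estimates that we quote. The main theorem is stated in Section \ref{ScEx}. The conditions are verified in Sections \ref{ScN1} and \ref{ScN23}, and Section \ref{ScConcl} lists some open questions.

Throughout, $C,c>0$ and $\theta\in(0,1)$ are constants which may change from line to line and do not depend on the position in the plane. We ignore rounding to integers.

\section{Abstract results}\label{ScAbs}

\subsection{Global observables}
Let $\T$ be $\Z$ or $\R$. In the first case integrals over time are sums. Let $G^t$, $t\in\T$, preserve a measure $\lambda$ on a disjoint union $Y=\bigcup_{z\in\Z^2}Y_z$ of \emph{cells}. Write $z(y)$ for the label of the cell containing $y$. We assume
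$$C^{-1}\le\lambda(Y_z)\le C,\qquad |z(G^ty)-z(y)|\le C(1+|t|),$$
where $|\cdot|$ is the maximum norm. Let $B(z,r)$ be the union of the cells with labels within distance $r$ of $z$. Functions on $\Z^2$ are regarded as functions on $Y$, and $\nabla$ is the discrete gradient. Put $G^t_*f=f\circ G^{-t}$.

\begin{defn}
For a bounded function $\Phi$ and a number $\bar\Phi$, let
$$\Phi_b(z)=(2b+1)^{-2}\int_{B(z,b)}(\Phi-\bar\Phi)\,d\lambda.$$
We say that $\Phi$ has average $\bar\Phi$ and belongs to
\begin{itemize}
\item $\G_O$ if $N^{-2}\int_{\{z(y)\in NQ\}}(\Phi-\bar\Phi)\,d\lambda\to0$ as $N\to\infty$, for every coordinate rectangle $Q\subset\R^2$;
\item $\G_{AO}$ if $\lim_{b\to\infty}\limsup_{N\to\infty}N^{-2}\sum_{|z|\le N}|\Phi_b(z)|=0$;
\item $\G_U$ if $\lim_{b\to\infty}\sup_z|\Phi_b(z)|=0$.
\end{itemize}
\end{defn}

These are equivalent forms of the averaging conditions in \cite[Definition 2.1]{DN}. They do not change if points are moved between cells at a bounded distance. Uniform continuity, which is part of the definition in \cite{DN}, will be imposed separately. Global global mixing means that
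$$\lim_{t\to\infty}\ \limsup_{\lambda(Q)\to\infty}\left|\frac1{\lambda(Q)}\int_Q\Phi_1\cdot\Phi_2\circ G^t\,d\lambda-\bar\Phi_1\bar\Phi_2\right|=0.$$
Here $Q$ runs over squares of cells, which must contain $Y_0$ unless the class is $\G_U$.

\subsection{Systems without periodicity}
Let $\cF$ be a $\sigma$-algebra which contains the cells and satisfies $G^{-t}\cF\subset\cF$ for $t\ge0$. In our examples its atoms are stable manifolds. Let $\E$ be the conditional expectation given $\cF$. The operators $P_t=\E G^t_*$, $t\ge0$, form a semigroup of positive contractions of every $L^p$. Put
$$E(t)=\sup_z\|P_t\one_{Y_z}\|_2^2.$$
A \emph{profile} is a family of functions $a_s$ on $\Z^2$, $s\ge0$, such that $\|a_s\|_1\le C$ and, for large $t$,
\begin{equation}\label{Profile}
\int_{2t}^\infty\|\nabla a_s\|_2^2\,ds\le C\,(E(t)+t^{-2}).
\end{equation}
Let $\bbL$ be a uniformly bounded set of functions $f$, each supported in some $B(z_f,C)$. We impose the following conditions, with constants independent of $z$ and $f$.

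\smallskip
(N1) {\bf (Displacement)} For $2\le p<\infty$, $t\ge1$ and finitely supported $\psi$,
$$\Big\|\sup_{0\le s\le t}|\psi\circ G^s-\psi|\Big\|_p\le C_p\sqrt t\,\|\nabla\psi\|_p.$$

(N2) {\bf (Domination)} For every $z$ there is a profile such that
$$\|P_t\one_{Y_z}\|_2^2\le C\int_0^\infty\theta^{|t-s|}\|a_s\|_2^2\,ds+C\theta^t.$$

(N3) {\bf (Local equilibrium)} For every $\eta>0$ and $f\in\bbL$ there are a profile $a_s$ and numbers $e_s\ge0$ such that, for $R\ge1$ and large $s$ and $t$,
$$\|(P_sf-a_s)\one_{B(z_f,R)}\|_1\le\eta+Re_s,\qquad\int_{2t}^\infty e_s^2\,ds\le C(E(t)+t^{-2}).$$
Here the constants, including those of the profile, may depend on $\eta$.

\begin{theorem}\label{ThDiff}
(a) If (N1) holds, then $G^1$ is conservative.

(b) If (N1) and (N2) hold, then $E(t)\le C/t$, and for every $p>0$, all $z_0$ and all large $t$,
$$C_p^{-1}t^{p/2}\le\int_{Y_{z_0}}|z(G^ty)-z_0|^p\,d\lambda\le C_pt^{p/2}.$$
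\end{theorem}

Call a bounded function $\Phi$ \emph{admissible} if $\|(I-\E)(\Phi\circ G^t)\|_\infty\to0$ as $t\to\infty$. Set
$$\Delta_t(z)=\sup_{f\in\bbL,\ z_f=z}\left|\int f\cdot(\Phi-\bar\Phi)\circ G^t\,d\lambda\right|.$$

\begin{theorem}\label{ThMix}
Assume (N1)--(N3), and let $\Phi$ be admissible. Then, as $t\to\infty$,

(a) $\Delta_t(z)\to0$ for every $z$, if $\Phi\in\G_O$;

(b) $\limsup_{N\to\infty}N^{-2}\sum_{|z|\le N}\Delta_t(z)\to0$, if $\Phi\in\G_{AO}$;

(c) $\sup_z\Delta_t(z)\to0$, if $\Phi\in\G_U$.
\end{theorem}

\section{Proofs}\label{ScProofs}

We use the Nash inequality on $\Z^2$,
\begin{equation}\label{Nash}
\|a\|_2^2\le C\|\nabla a\|_2\|a\|_1.
\end{equation}

\subsection{Recurrence and diffusive bounds}

\begin{proof}[Proof of Theorem \ref{ThDiff}]
(a) Let $A$ be a wandering set contained in one cell. A logarithmic cutoff gives a finitely supported $\psi$ which equals $1$ on this cell and has $\|\nabla\psi\|_2$ as small as we wish. The sets $G^{-k}A$, $1\le k\le n$, are disjoint. At points of their union outside the support of $\psi$, the supremum in (N1) is at least $1$. Hence
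$$n\lambda(A)-\lambda(\operatorname{supp}\psi)\le Cn\|\nabla\psi\|_2^2.$$
Letting $n\to\infty$ gives $\lambda(A)\le C\|\nabla\psi\|_2^2$, so $\lambda(A)=0$.

(b) The norm $\|P_t\one_{Y_z}\|_2$ is nonincreasing in $t$. Integrate (N2) over $[3t,4t]$, and use \eqref{Nash} and \eqref{Profile}. This gives
$$t\|P_{4t}\one_{Y_z}\|_2^2\le C\int_{2t}^{5t}\|a_s\|_2^2\,ds+C\le C\sqrt{tE(t)}+C.$$
So $u(t)=tE(t)$ satisfies $u(4t)\le C\sqrt{u(t)}+C$, and $u$ is bounded.

Take $K$ large, and put $t_j=2^{-j}t$ and $R_j=2^{-j/4}K\sqrt t$ as long as $t_j\ge1$. At the smallest of these times, every orbit from $Y_{z_0}$ is in the corresponding $B(z_0,R_j)$. So if $G^ty\notin B(z_0,R_0)$, then for some $j\ge1$
$$G^{t_j}y\in A_j:=B(z_0,R_j)\setminus G^{-t_j}B(z_0,R_{j-1}).$$
Condition (N1), applied to a linear cutoff, gives $\lambda(A_j)\le C_pt_j^{p/2}R_j^{2-p}$. Since $A_j\in\cF$,
$$\lambda(Y_{z_0}\cap G^{-t_j}A_j)\le\big(E(t_j)\lambda(A_j)\big)^{1/2}\le C_p\big(K^{-2}2^{-j/2}\big)^{(p-2)/4}.$$
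Summing over $j$, we get for every $p>2$
\begin{equation}\label{Tight}
\lambda\big(y\in Y_{z_0}:|z(G^ty)-z_0|>K\sqrt t\big)\le C_pK^{-(p-2)/2}.
\end{equation}
This proves the upper bounds. The lower bounds follow from
$$\lambda\big(Y_{z_0}\cap G^{-t}B(z_0,\delta\sqrt t)\big)\le CE(t)^{1/2}(1+\delta\sqrt t)\le C(\delta+t^{-1/2}).\qedhere$$
\end{proof}

\subsection{Global mixing}

\begin{lemma}\label{LmSlow}
Assume (N1)--(N3). For every $\eta>0$ there is $D$ with the following property. For all large $t$ and all $f\in\bbL$ there is a function $\psi$ on $\Z^2$, supported in $B(z_f,D\sqrt t)$, such that
$$\|P_tf-\psi\|_1\le10\eta,\qquad\|\psi\|_2\le D/\sqrt t,\qquad\|\nabla\psi\|_2\le D/t.$$
\end{lemma}

\begin{proof}
By \eqref{Tight}, choose $K$ so that for all $s\le t$ the $L^1$ norm of $P_sf$ outside $B(z_f,K\sqrt t)$ is at most $\eta$. Let $\omega$ be a linear cutoff equal to $1$ on this set and to $0$ outside $B(z_f,2K\sqrt t)$. Take $a_s,e_s$ from (N3). Call $s\in[t/4,t]$ \emph{$D$-good} if $\|\nabla a_s\|_2+e_s\le D/t$. Since $E(t)\le C/t$, the other times in $[t/4,t]$ have measure at most $C_\eta t/D^2$. If $s$ is $D$-good and $t$ is large, then by \eqref{Nash} and (N3) the function $\psi_s=\omega a_s$ satisfies
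\begin{equation}\label{Good}
\|P_sf-\psi_s\|_1\le3\eta,\qquad\|\psi_s\|_2^2\le C_\eta D/t,\qquad\|\nabla\psi_s\|_2\le C_\eta D/t.
\end{equation}

It remains to pass from good times to the time $t$. Choose $D_1$ so that there is a $D_1$-good time $m\le t/2$. Let $0\le h\le\delta t$. The function $G^h_*\psi_m-\psi_m$ is supported on a set of measure $CK^2t$. By (N1) its $L^1$ norm is at most $C_\eta KD_1\sqrt\delta$, which is less than $\eta$ if $\delta$ is small. Therefore $\|P_{m+h}f-P_mf\|_1\le7\eta$. Applying $P_{t-h-m}$, we get $\|P_tf-P_{t-h}f\|_1\le7\eta$. Finally, choose $D_2$ so that there is a $D_2$-good time $s\in[t-\delta t,t]$, and take $\psi=\psi_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMix}]
We may assume $\bar\Phi=0$. Fix $\eta$, and then fix $k$ with $\|(I-\E)(\Phi\circ G^k)\|_\infty\le\eta$. By Lemma \ref{LmSlow},
$$\int f\cdot\Phi\circ G^{t+k}\,d\lambda=\int P_tf\cdot\Phi\circ G^k\,d\lambda+O(\eta)=\int G^k_*\psi\cdot\Phi\,d\lambda+O(\eta).$$
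By (N1), $\|G^k_*\psi-\psi\|_1\to0$ as $t\to\infty$. Replacing $\psi$ by its moving average over squares of radius $b$ changes it in $L^1$ by at most $Cb\|\nabla\psi\|_1\le C_\eta b/\sqrt t$. The integral of $\Phi$ against this moving average is $\sum_z\psi(z)\Phi_b(z)$. Hence, for large $t$,
$$\Delta_{t+k}(z_0)\le C\eta+\frac{C_\eta b}{\sqrt t}+C_\eta\Big(\frac1t\sum_{|z-z_0|\le D\sqrt t}\Phi_b(z)^2\Big)^{1/2}.$$

For (a), take $b=\delta\sqrt t$ with $C_\eta\delta\le\eta$. Then $\Phi_b(z)\to0$ uniformly on the range of summation. Indeed, after rescaling, the squares involved are approximated by finitely many fixed ones. For (b), take $b$ large and independent of $t$, average over $|z_0|\le N$, and let first $N$ and then $t$ tend to infinity. The same choice of $b$ gives (c).
\end{proof}

\section{Preliminaries on Lorentz gas}\label{ScPrel}

\subsection{The model}
A particle moves in $\R^2$ according to $\ddot q=-\nabla U(q)$, with energy $\frac12|\dot q|^2+U(q)=\frac12$, and is reflected elastically by disjoint convex scatterers. We assume that the following holds for some $\Gamma>1$.

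\smallskip
(G) The boundaries of the scatterers are $C^3$. Their curvature lies in $[\Gamma^{-1},\Gamma]$ and its derivative is bounded by $\Gamma$. Distinct scatterers are at distance at least $\Gamma^{-1}$. Every trajectory has a collision in each time interval of length $\Gamma$.
\smallskip

We also assume $\|U\|_{C^3}\le\eps_0$, where $\eps_0$ is small in terms of $\Gamma$.

The collision space $X$ is a union of cylinders, one for each scatterer. The coordinates are the arc length $r$ and the angle of reflection $\phi\in[-\pi/2,\pi/2]$, oriented so that the tangential velocity is $|\dot q|\sin\phi$. The collision map $T$ preserves $d\mu=|\dot q|\cos\phi\,dr\,d\phi$. The involution $\phi\mapsto-\phi$ preserves $\mu$ and conjugates $T$ to $T^{-1}$.

Mark a point on each scatterer and tile the plane by large equal squares. The cell $X_z$ is the union of the cylinders whose marked points lie in square number $z$. We also write $B(z,r)$ for unions of these cells.

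\subsection{Hyperbolicity}
The homogeneity lines $|\phi|=\pi/2-j^{-2}$, $j\ge k_0$, cut each cylinder into annuli, which we call \emph{chambers}. The chambers between lines $j$ and $j+1$ have \emph{index} $j$, and the central one has index $1$. Thus $\cos\phi\asymp j^{-2}$ in a chamber of index $j$. Let $\cS_0$ be the union of these lines and the lines $|\phi|=\pi/2$, and let $\cS_n=\bigcup_{k=0}^nT^{-k}\cS_0$.

A stable (unstable) curve is a graph of bounded curvature with slope in $[-C,-c]$ (in $[c,C]$). Let $W^s(x)$ be the maximal homogeneous stable manifold of $x$. We call it a \emph{stable leaf}; it does not meet any $\cS_n$. Let $r^s(x)$ be the distance from $x$ to the nearer end of $W^s(x)$, and put $\zeta^s=1/|W^s|$. Let $S$ be the conditional expectation with respect to the partition into stable leaves. The unstable counterparts are $W^u$, $r^u$, $\zeta^u$ and $V$.

We quote the following standard facts, together with their time reversals.

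\smallskip
(F1) Stable leaves are stable curves, and $TW^s(x)\subset W^s(Tx)$. The map $T^n$ contracts them by a factor at most $C\Lambda^{-n}$, where $\Lambda>1$. If $w$ is a stable or horizontal vector at $Tx$, then $|DT^{-1}w|\asymp|w|/\cos\phi(x)$.

(F2) The preimage of a stable curve or a horizontal line consists of boundedly many stable curves. Each stable curve in $\cS_n$ can be continued within $\cS_n$, as a decreasing curve, until it leaves the chamber.

(F3) The conditional measure on a stable leaf has density comparable to $\zeta^s$. The logarithm of this density is uniformly $\frac13$-H\"older.

(F4) (Growth Lemma) We have $S(\zeta^s\circ T^{-n})\le C\theta^n\zeta^s+C$. On any unstable curve contained in a chamber, the set $\{r^s<\eps\}$ has length at most $C\eps$.

(F5) The holonomy along stable leaves between two unstable curves in one chamber is absolutely continuous. Its Jacobian $J$ satisfies $|\log J|\le C(d^{1/3}+\beta)$, where $d$ is the distance between corresponding points and $\beta$ is the angle between the tangents at them.
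\smallskip

See \cite[Chapters 4, 5 and 7]{CM} for $U=0$ and \cite{Ch01,Ch08} for small forces. The proofs there are written for tables on a torus. They involve only neighborhoods of orbits and the bounds in (G), and are used in the same way for non-compact or varying tables in \cite{L03,SYZ,DN}. We use no mixing property of any Sinai billiard.

Foliating a chamber $\fa$ of index $j$ by unstable segments, we get from (F4)
\begin{equation}\label{Short}
\mu(\fa\cap\{r^s<\eps\})\le C\eps j^{-2},\qquad\text{and hence}\qquad\int_{X_z}\zeta^s\,d\mu\le C.
\end{equation}
Next, let $\gamma\subset\fa$ be a stable curve with length element $dl$, and let $F\ge0$ be constant on unstable leaves. Then
\begin{equation}\label{Trace}
\int_\gamma F\cos\phi\,dl\le C\int_\fa F\zeta^u\,d\mu.
\end{equation}
To see this, extend $\gamma$ across $\fa$ and integrate $F\zeta^u$ over its translates $\gamma+(u,0)$. The leaf $W^u(y)$ of a point $y\in\gamma$ meets these translates for a set of $u$ of length at least $c/\zeta^u(y)$. By (F5) the holonomies have bounded Jacobians, and \eqref{Trace} follows.

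\subsection{Maps and flows}\label{SSFlow}
We treat both cases together. For the flow, $G^t$ is the billiard flow and $\tau$ is the flight time. For the map, $G^t=T^t$ and $\tau\equiv1$. Let $\tau_n$, $n\in\Z$, be the cocycle generated by $\tau$. Put
$$\chi^s=\sum_{k\ge0}(I-S)(\tau\circ T^k),\qquad\chi^u=-\sum_{k\ge1}(I-V)(\tau\circ T^{-k}).$$
Both functions vanish for the map.

For the flow, let $\vartheta=\sin\phi\,dr$. The action $\mathcal A=\int_0^\tau|\dot q|^2dt$ satisfies $d\mathcal A=T^*(|\dot q|\vartheta)-|\dot q|\vartheta$, and $\tau=\mathcal A+2\int_0^\tau U\,dt$. Therefore
$$|d\tau(w)-(T^*\vartheta-\vartheta)(w)|\le C\eps_0(|w|+|DTw|).$$
By (F1) the two series converge exponentially. Summing along orbits gives
\begin{equation}\label{Lag}
|d\chi^s+\vartheta|\le C\eps_0\ \text{ along }W^s,\qquad|d\chi^u+\vartheta|\le C\eps_0\ \text{ along }W^u.
\end{equation}

Let $\chi=\chi^s-\inf_{W^s}\chi^s\ge0$. The function $\tau^+=\tau-\chi+\chi\circ T$ is bounded and constant on stable leaves. Evaluating it where $\chi$ is close to $0$ shows that $\tau^+\ge\inf\tau$. So almost every point of the phase space $Y$ is uniquely of the form $G^{\chi(x)+u}x$ with $0\le u<\tau^+(x)$. The measure $\lambda=\mu\times du$ is the Liouville measure. Let $Y_z$ consist of the points with $x\in X_z$. The atoms of $\cF$ are obtained by fixing $u$ and letting $x$ run over a stable leaf. This is the setting of Section \ref{ScAbs}. For the map, $Y=X$ and $\E=S$.

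A density $\Psi$ on $X\times\T$ projects to the density
$$\iota\Psi(G^ux)=\sum_{n\in\Z}\Psi(T^nx,u-\tau_n(x))$$
on $Y$. Fix $M$. Let $\bbL$ be the set of functions $\iota f_0$, where $f_0$ is supported in some $X_z\times[-M,M]$, is bounded by $M$, and is $M$-Lipschitz over each cylinder.

\section{Examples}\label{ScEx}

\subsection{Lorentz gas with arbitrary scatterers}

\begin{theorem}\label{ThMain}
For every $\Gamma$ there is $\eps_0>0$ such that the following holds. Consider a Lorentz gas satisfying (G), in a potential with $\|U\|_{C^3}\le\eps_0$. Then both the collision map and the flow have these properties.

(a) Local global mixing \eqref{LG} holds for every $f\in L^1$ and every uniformly continuous $\Phi\in\G_O$.

(b) Global global mixing holds for the uniformly continuous functions in $\G_{AO}$, and for those in $\G_U$.

(c) The system is recurrent.

(d) If the initial point is distributed according to the normalized invariant measure on a cell, then for every $p>0$ and large $t$ the mean of $|q(t)-q(0)|^p$ is comparable to $t^{p/2}$, uniformly over the cells.
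\end{theorem}

\begin{proof}
In Sections \ref{ScN1} and \ref{ScN23} we verify (N1)--(N3) for every $M$. Parts (c) and (d) then follow from Theorem \ref{ThDiff}.

For the map, a bounded uniformly continuous $\Phi$ is admissible by (F1). For the flow, put $\Phi^\delta=\delta^{-1}\int_0^\delta\Phi\circ G^u\,du$. Two orbits starting on one atom of $\cF$ are $O(\theta^t)$-close during $[t,t+\delta]$, except for a set of times of length $O(\theta^t)$ near collisions. So $\Phi^\delta$ is admissible. It lies in the same classes as $\Phi$ and has the same average. Replacing $\Phi$ by $\Phi^\delta$ changes $\Delta_t$ by $O(\delta)$, since $\|f-G^u_*f\|_1\le C|u|$ for $f\in\bbL$. Thus the conclusions of Theorem \ref{ThMix} hold for $\Phi$.

As $M$ varies, the classes $\bbL$ span a dense subspace of $L^1$. This proves (a).

For (b), write $\Phi_1=\sum_z\iota f_z$, where
$$f_z(x,u)=\Phi_1(G^ux)\,\one_{X_z}(x)\,\one_{[0,\tau(x))}(u).$$
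The function $\tau$ is uniformly Lipschitz away from any fixed neighborhood of its singular curves, and each cell contains boundedly many of these. So for large $M$, every $\iota f_z$ is within $\eta$ in $L^1$ of an element of $\bbL$. It follows that
$$\left|\int_Q\Phi_1\cdot(\Phi_2-\bar\Phi_2)\circ G^t\,d\lambda\right|\le C\eta\lambda(Q)+\sum_{Y_z\subset Q}\Delta_t(z)+C\lambda(Q)^{1/2},$$
where $\Delta_t$ refers to $\Phi_2$. Now apply Theorem \ref{ThMix}(b) or (c).
\end{proof}

Part (b) is false for $\G_O$, already for periodic gases, by the construction in \cite[Example 2.6]{DN}. Some restriction on $U$ is needed in (a), because a large potential can trap a set of orbits of positive measure; see \cite[\S\S6.2 and 6.5]{DN}.

\subsection{Coulomb and other small potentials}
For periodic scatterers and a small potential which vanishes at infinity together with its gradient, \cite[Theorem 6.5]{DN} gives local global mixing on $\G_U$. Theorem \ref{ThMain} extends this to $\G_O$, and requires neither periodicity nor decay. In particular it covers observables given by an ergodic random environment, which typically lie outside $\G_U$. Part (c) also decides the dichotomy of \cite[Lemma 7.1]{DN}: the gas in a weak Coulomb field is recurrent, and therefore ergodic.

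\subsection{Random and quasiperiodic configurations}
For $U=0$ the theorem applies to each individual configuration satisfying (G), with no statistical assumption. By (c) and \cite[Theorem 4.2]{L03} (recurrence implies ergodicity), every such gas is ergodic. The recurrence hypothesis in the K-mixing theorem of \cite{CL} is also automatic for these gases.

\section{Condition (N1) and the energy estimate}\label{ScN1}

\subsection{Regular families}
Put $S_k=T_*^kST_*^{-k}$ and $V_k=T_*^{-k}VT_*^k$. For $k\ge0$ these projections average over pieces of leaves of length $O(\Lambda^{-k})$.

A family $\rho=(\rho_z)_{z\in\Z^2}$ of complex functions on $X$ is \emph{regular} if it is bounded in $L^p$ for every $p<\infty$, and
\begin{equation}\label{Reg}
\|\rho_z\one_{X\setminus B(z,k)}\|_1+\|(I-S_k)\rho_z\|_1+\|(I-V_k)\rho_z\|_1\le C\theta^k,\qquad k\ge0.
\end{equation}
It is \emph{localized} if we keep only the first term in \eqref{Reg}. By interpolation, \eqref{Reg} then holds in each $L^p$, with constants depending on $p$. A bounded function $w$ is a \emph{multiplier} if $(w\one_{X_z})$ is regular. When families depend on parameters, all constants are understood to be uniform.

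Regularity is preserved by sums, by $T_*^{\pm1}$, by multipliers, and by forming $\sum_{z'}c_{z,z'}\rho_{z'}$ with $|c_{z,z'}|\le C\theta^{|z-z'|}$. Products and Lipschitz functions of multipliers are multipliers. We also need a rule for series. Suppose that the $j$-th term is $O(\theta^j)$ in each $L^p$ and satisfies \eqref{Reg} with $C^{j+1}$ in place of $C$. Then the sum is regular, as one sees by discarding the terms with $j>ck$.

\begin{lemma}\label{LmSmooth}
If $|g|\le1$ and $S_mg=g$, then $\|(I-S_{2m})Vg\|_{L^1(X_z)}\le C\theta^m$.

Consequently, $S$ and $V$ preserve regular families and multipliers. Moreover $V(wS\rho)$ is regular whenever $\rho$ is localized and $w$ is a multiplier.
\end{lemma}

\begin{proof}
Distribute $x$ according to $\mu$ on $X_z$, and $x'$ according to the conditional measure on $T^{2m}W^s(T^{-2m}x)$. Then $x'$ has the same distribution as $x$. It suffices to bound the mean of $|Vg(x)-Vg(x')|$.

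The points $v=T^{-m}x$ and $v'=T^{-m}x'$ lie on one stable leaf. Their distance is $O(\Lambda^{-m})$, and so are the lengths of $\gamma=T^{-m}W^u(x)$ and $\gamma'=T^{-m}W^u(x')$. Put $\eps=\Lambda^{-m/2}$. Discard the pairs with $\min(r^u(v),r^u(v'))<\eps$, and the points of $\gamma$ and $\gamma'$ where $r^s<\eps$. By \eqref{Short}, applied to $O(m^2)$ cells, this costs $O(m^2\eps)$ on average.

The stable leaf of a remaining point $y\in\gamma$ meets $W^u(v')$ at a point $y'$. We claim that $y'\in\gamma'$. Otherwise $\cS_m$ meets the arc $v'y'$, and by (F2) a curve of $\cS_m$ crosses the quadrilateral $vyy'v'$. It cannot meet the stable sides, so it meets $\gamma$, which is impossible. The same holds with $\gamma$ and $\gamma'$ interchanged.

The leaves $W^u(v)$ and $W^u(v')$ do not cross, have bounded curvature, and extend by $\eps$ on both sides. So the directions of $\gamma$ and $\gamma'$ differ by $O(\eps)$. By (F3) and (F5), the holonomy matches the normalized conditional measures on $\gamma$ and $\gamma'$, up to $O(\theta^m)$ and a constant times the discarded mass. Since $g\circ T^m$ is constant on stable leaves, the first claim follows.

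For the others, approximate the function to which $V$ is applied by its image under $S_m$. Truncate this at height $\theta^{-m/2}$ and apply the first claim in $O(m^2)$ cells. Finally, $V_kV=V$ for $k\ge0$. The case of $S$ is symmetric.
\end{proof}

The functions $\phi$ and $\tau$ are multipliers by (F1). By Lemma \ref{LmSmooth} and the rule for series, so are $\chi^s$ and $\chi^u$.

\subsection{The decomposition}
Flows will be handled by the Fourier transform in time. Let $|\xi|\le\Xi$, where $\Xi=\pi$ for the map and $\Xi$ is arbitrary but fixed for the flow. Put
$$T_\xi\rho=T_*(e^{i\xi\tau}\rho),\qquad S^\xi=e^{-i\xi\chi^s}Se^{i\xi\chi^s},\qquad V^\xi=e^{-i\xi\chi^u}Ve^{i\xi\chi^u}.$$
We write $\rho\sim\rho'$ if there are regular families $\alpha,\beta,\gamma$ with
$$\rho-\rho'=\alpha+\beta+(T_\xi-I)\gamma,\qquad S^\xi\alpha=0,\qquad V^\xi\beta=0.$$
For $n\ge1$ define the seminorm
$$\cN(\rho)=\sup_{\|c\|_2\le1}\frac1{\sqrt n}\Big\|\sum_{k=0}^{n-1}T_\xi^k\sum_zc_z\rho_z\Big\|_2.$$
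All bounds on $\cN$ below are uniform in $n$ and $\xi$.

\begin{lemma}\label{LmMart}
If $\rho\sim0$, then $\cN(\rho)\le C$. If $\rho\sim0$ for $\xi=0$, then for $2\le p<\infty$
$$\Big\|\max_{m\le n}\Big|\sum_{k<m}\sum_zc_z\,\rho_z\circ T^k\Big|\Big\|_p\le C_p\sqrt n\,\|c\|_p.$$
\end{lemma}

\begin{proof}
Let $\alpha'=e^{i\xi\chi^s}\alpha$. Since $S\alpha'=0$,
$$\sum_zc_z\alpha'_z=\sum_{k\ge0}d_k,\qquad d_k=(S_{k+1}-S_k)\sum_zc_z\alpha'_z.$$
The $L^p$ norm of $(S_{k+1}-S_k)\alpha'_z$ on $X_{z'}$ is at most $C\theta^{k+|z-z'|}$. Hence $\|d_k\|_p\le C\theta^k\|c\|_p$.

Multiplication by $e^{i\xi\chi^s}$ conjugates $T_\xi$ to $T_*e^{i\xi\tau'}$, where $\tau'=\tau-\chi^s+\chi^s\circ T$ is constant on stable leaves. The $j$-th power of this operator maps $d_k$ into the range of $S_{k+j+1}-S_{k+j}$. These ranges are orthogonal, so $\cN(\alpha)\le C$. For $\xi=0$, the functions $d_k\circ T^j$, $j\ge0$, are reverse martingale differences. The inequalities of Burkholder and Doob give the second bound for $\alpha$.

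The term $\beta$ is treated in the same way, with time reversed. The coboundary telescopes, and contributes at most $Cn^{1/p}\|c\|_p$ to the maximum.
\end{proof}

\begin{proposition}\label{PrKey}
Let $\rho$ be regular.

(a) If $\mu(\rho_z)=0$ for all $z$, then $\rho\sim0$ for $\xi=0$.

(b) We have $|\xi|\cN(\rho)\le C$. If $\mu(\rho_z)=0$ for all $z$, then $\cN(\rho)\le C$.
\end{proposition}

The proof takes up the next three subsections.

\subsection{Inside a chamber}
Fix $j_0$, to be chosen in terms of $\Gamma$, and call a chamber \emph{wide} if its index is at most $j_0$. The operators $S^\xi$ and $V^\xi$ act on each chamber separately. Let $\Pi$ denote averaging over chambers. The next lemma is a uniform version of the local ergodic theorem. Its first step follows the idea of the tail bound in \cite{SC,L03}.

\begin{lemma}\label{LmHopf}
Let $\eps_0$ be small. For all $\eta,\xi_1>0$ there is $\sigma>0$ with the following property. Let $g$ be a function on a wide chamber, with $|g|\le1$ and
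$$\|g-S^\xi g\|_1+\|g-V^\xi g\|_1\le\sigma.$$
If $\xi=0$, then $\|g-\Pi g\|_1\le\eta$. For the flow, if $\xi_1\le|\xi|\le\Xi$, then $\|g\|_1\le\eta$.
\end{lemma}

\begin{proof}
Let $Q$ be a coordinate rectangle at a fixed distance from the boundary of the chamber, and let $h\in\R^2$ be small. Let $A$ be a large constant, and put $\delta=A^2|h|$.

\smallskip
{\bf Step 1: Long leaves of one kind.} We show that the set of $x\in Q$ with
\begin{equation}\label{Both}
\min(r^s(x),r^s(x+h))<\delta\quad\text{and}\quad\min(r^u(x),r^u(x+h))<\delta
\end{equation}
has measure $o(|h|)$, uniformly over the wide chambers. Fix $k$ and $J$. Suppose that $r^s(x)<\delta$; the case of $x+h$ is the same. Let $p$ be the nearer end of $W^s(x)$.

If $p\notin\cS_k$, then by maximality $T^kp$ is an end of $W^s(T^kx)$. So $r^s(T^kx)\le C\Lambda^{-k}\delta$. By \eqref{Short}, such $x$ have measure $O(k^2\Lambda^{-k}\delta)$.

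Otherwise the orbit of $p$ first meets $\cS_0$ at a time $1\le n\le k$. Suppose it does so on a homogeneity line numbered above $J$. Then $T^nx$ lies in a chamber of index at least $J$, and $r^s(T^nx)\le C\delta$. By \eqref{Short}, such $x$ have measure $O(k^3\delta/J)$.

In the remaining case, (F2) shows that $x$ is within $\delta$ of one of at most $C_{k,J}$ stable curves. Cover these neighborhoods by translates of the curves. By (F4), the second condition in \eqref{Both} holds on a set of length $O(\delta)$ in each translate. So this case contributes at most $C_{k,J}\delta^2$. The claim follows by choosing first $k$ and then $J$ large.

\smallskip
{\bf Step 2: Joining $x$ to $x+h$.} Suppose that $r^s(x),r^s(x+h)\ge\delta$. The two stable leaves do not cross. So the difference $d\ge0$ of their graphs, centered at $x$, satisfies $d(u)+d(-u)\le C|h|+Cu^2$. For small $h$ they therefore stay $C|h|$-close near $x$, with $C$ independent of $A$.

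Thus, if $y\in W^s(x)$, $|y-x|\le A|h|$ and $r^u(y)\ge C'|h|$, the leaf $W^u(y)$ meets $W^s(x+h)$ at a point $y'$. By (F4), such points $y$ fill a set of length at least $|h|$, provided $A=A(\Gamma)$ is large.

Put $g^s=S^\xi g$ and $D=|S^\xi g-V^\xi g|$. Follow the path $x,y,y',x+h$. The integral of $\vartheta$ along it is $\vartheta_x(h)+O(|h|^2)$. By \eqref{Lag},
$$|g^s(x+h)-e^{i\xi\vartheta_x(h)}g^s(x)|\le C|\xi|(\eps_0|h|+|h|^2)|g^s(x)|+D(y)+D(y').$$
After averaging over $y$, (F3) and (F5) bound the last two terms by $C|h|^{-1}(SD(x)+SD(x+h))$. The same argument applies, with stable and unstable interchanged, when the second condition in \eqref{Both} fails. Together with Step 1 this gives
\begin{equation}\label{Incr}
\int_Q|g(x+h)-e^{i\xi\vartheta_x(h)}g(x)|\,dx\le C\eps_0|\xi||h|\int_Q|g|\,dx+C_h\sigma+o(|h|).
\end{equation}

\smallskip
{\bf Step 3: Passing to a limit.} Suppose that the lemma fails, and take counterexamples with $\sigma\to0$. Along a subsequence, the chambers converge as annuli and $\xi$ converges. Averaging \eqref{Incr} over small $h$ shows that the functions $g$ are close to their mollifications. So we may assume that they converge in $L^1$. By \eqref{Incr} the limit, again called $g$, is Lipschitz and satisfies
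$$|dg-i\xi g\vartheta|\le C\eps_0|\xi||g|.$$
If $\xi=0$, then $g$ is constant, a contradiction. In the other case $g\not\equiv0$, so by Gronwall's inequality $g$ has no zeros. The closed form $\xi^{-1}\operatorname{Im}(dg/g)$ is then within $C\eps_0$ of $\vartheta$. But a wide chamber contains a rectangle of bounded perimeter around which $|\oint\vartheta|\ge c$. This is impossible for small $\eps_0$, and the threshold depends only on $\Gamma$ and $j_0$.
\end{proof}

Let $K_\xi=S^\xi V^\xi S^\xi$ and $K=K_0$. Let $X^\eps$ be the union of the stable leaves of length at least $\eps$ in wide chambers.

\begin{lemma}\label{LmSampler}
Fix $\eps,\xi_1>0$. As $N\to\infty$, $\|\one_{X^\eps}(K^N-\Pi)\|_{\infty\to\infty}\to0$. For the flow, $\|\one_{X^\eps}K_\xi^N\|_{\infty\to\infty}\to0$ uniformly for $\xi_1\le|\xi|\le\Xi$.
\end{lemma}

\begin{proof}
Work in one chamber. Let $|g|\le1$ and $g_n=K_\xi^ng$. For $n\ge1$ we have $S^\xi g_n=g_n$ and
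$$\|g_n-V^\xi g_n\|_2^2\le\|g_n\|_2^2-\|g_{n+1}\|_2^2.$$
The right side is $O(1/N)$ for some $n<N$. By Lemma \ref{LmHopf} and contraction, $g_{N-1}-\Pi g$ is small in $L^1$ in the first case, and $g_{N-1}$ is small in $L^1$ in the second.

Now let $|v|\le2$ and $\delta>0$. On a leaf of length at least $\eps$, apply (F4) where $r^u<\delta$ and \eqref{Trace} elsewhere. We get
$$|K_\xi v|\le SVS|v|\le C\eps^{-1}(\delta+\delta^{-1}\|v\|_1).$$
One more application of $K_\xi$ therefore makes the $L^1$ estimates uniform on $X^\eps$.
\end{proof}

\subsection{Between chambers}
Call two scatterers \emph{neighbors} if their closed Voronoi cells intersect. By (G) these cells have bounded diameter. So scatterers at distance $d$ are joined by a chain of $O(1+d)$ neighbors. By Lebesgue's covering theorem, every scatterer is within a bounded distance of three pairwise neighboring ones.

\begin{lemma}\label{LmGraph}
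If $j_0$ is large in terms of $\Gamma$, there is $c_*>0$ with the following property. For wide chambers, write $\fa\to\fb$ if $\mu(\fa\cap T^{-1}\fb)\ge c_*$.

(a) For every ordered pair of neighbors, $\fa\to\fb$ for some chamber $\fa$ of the first and some chamber $\fb$ of the second.

(b) If $\fb,\fb'$ are adjacent wide chambers of one scatterer, then $\fa\to\fb$ and $\fa\to\fb'$ for some $\fa$.
\end{lemma}

\begin{proof}
(a) The two scatterers touch an empty disc of bounded radius. The chord joining the points of contact has length at least $\Gamma^{-1}$. So it makes a definite angle with both boundaries and keeps a definite distance from all other scatterers. The trajectories close to this chord give the claim, also in a small potential.

(b) Consider the line separating $\fb$ from $\fb'$. By (F1) and (F2), the part of it which $T^{-1}$ sends into $\{\cos\phi<\delta\}$ has length $O(\delta)$. So at least half of the line is covered by the closures of images of wide chambers. The boundaries of these images consist of boundedly many unstable curves, which are transversal to the line. Hence one image contains a square of definite size centered on the line.
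\end{proof}

\subsection{Proof of Proposition \ref{PrKey}}
By (F4) there are $n_0$ and $\eps_*$ such that $S(\zeta^s\circ T^{-n_0})\le\zeta^s/2$ wherever $\zeta^s>1/\eps_*$. Iterating this and using \eqref{Short}, we get
\begin{equation}\label{Stop}
\mu\big(x\in X_z:|W^s(T^{-n}x)|<\eps_*\text{ for all }0\le n<j\big)\le C\theta^j.
\end{equation}
Fix $j_0$ so large that Lemma \ref{LmGraph} applies and all leaves of length at least $\eps_*$ lie in wide chambers.

The multiplier $S(\phi^2)-(S\phi)^2$ is comparable to $|W^s|^2$. Taking a Lipschitz function of it, we obtain for any $\eps\le\eps_*$ a multiplier $\ell$ with $\one_{X^\eps}\le\ell\le\one_{X^{c\eps}}$. Take $\eps$ so small that in each wide chamber $\Pi\ell\ge1/2$ and $\mu(\ell<1)\le c_*/4$. For wide $\fa$ put $\pi_\fa=\ell\one_\fa/\mu(\ell\one_\fa)$.

\smallskip
{\bf Step 1: Moving to long leaves.} For regular $\rho$ let
$$v=\sum_{j\ge0}\big(T_\xi^{-1}(1-\ell)\big)^j\rho.$$
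By \eqref{Stop} and H\"older's inequality, the $j$-th term is $O(\theta^j)$ in each $L^p$. By the rule for series, $v$ is regular. Since $\rho=\ell v+(I-T_\xi^{-1})(1-\ell)v$, we have $\rho\sim f$, where $f=\ell v$ is supported in $\{\ell>0\}$.

\smallskip
{\bf Step 2: Solving in each chamber.} If $h$ is regular and $w$ is a multiplier, then $h\,Sw$ and $w\,S^\xi h$ have the same image under $S^\xi$. So $h\,Sw\sim w\,S^\xi h$, and likewise for $V$. Using this $3N$ times gives
$$A_\xi h:=h\,K^N\ell-\ell\,K_\xi^Nh\sim0.$$
Let $A_\xi$ act on functions supported in $\{\ell>0\}$. The operators $K_\xi$ are self-adjoint. So by duality and interpolation, Lemma \ref{LmSampler} controls their compressions to this set in every $L^p$.

Choose first $N$ large and then $\xi_0$ small. For $|\xi|\le\xi_0$, the operator $h\mapsto A_\xi h+\ell\,\Pi h$ is within $1/4$ of multiplication by $\Pi\ell$ in every $L^p$. For the map this holds for all $\xi$, because $K_\xi=K$. So we can solve
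$$f=A_\xi h+\ell\,\Pi h$$
chamber by chamber, and the solution $h$ is localized. It is in fact regular. Indeed,
$$h=\big(f-\ell\,\Pi h+\ell K_\xi^Nh\big)/\max(K^N\ell,1/4),$$
and $K_\xi^Nh$ is regular by Lemma \ref{LmSmooth}. We conclude that
\begin{equation}\label{Reduce}
\rho_z\sim\sum_\fa c_{z,\fa}\pi_\fa,\qquad|c_{z,\fa}|\le C\theta^{|z-z(\fa)|}.
\end{equation}
When $K_\xi=K$ we have $\mu(A_\xi h)=0$. In this case a regular $f$ supported in $\fa\cap\{\ell>0\}$ satisfies $f\sim\mu(f)\pi_\fa$.

For the flow and $\xi_1\le|\xi|\le\Xi$, take $N$ large in terms of $\xi_1$ and $\Xi$. Then $A_\xi$ itself is within $1/4$ of multiplication by $\Pi\ell$. The same argument gives $\rho\sim0$. So (b) holds for the flow outside any neighborhood of $\xi=0$, and for the flow we assume from now on that $|\xi|\le\xi_0$.

\smallskip
{\bf Step 3: Proof of (a).} Let $\fa\to\fb$ and $f=(\ell\one_\fa)\cdot(\ell\one_\fb)\circ T$. Then $\mu(f)\ge c_*/2$ and $f\sim T_\xi f$. Apply Step 2 to both sides. For $\xi=0$, and for all $\xi$ in the case of the map, we get
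\begin{equation}\label{Edge}
\pi_\fa\sim e^{i\xi}\pi_\fb.
\end{equation}
Let $\xi=0$. By Lemma \ref{LmGraph}, two wide chambers at distance $d$ are joined by $O(1+d)$ such relations. If $\mu(\rho_z)=0$, then integrating \eqref{Reduce} gives $\sum_\fa c_{z,\fa}=0$. The coefficients decay exponentially, so we may sum the relations and obtain $\rho\sim0$.

\smallskip
{\bf Step 4: Reduction of (b) to one inequality.} Let $\cN_*$ be the supremum of $\cN((\pi_{\fa(z)})_z)$ over all choices of wide chambers $\fa(z)\subset X_z$. It is finite for each $n$. By \eqref{Reduce} and Lemma \ref{LmMart},
\begin{equation}\label{All}
\cN(\rho)\le C(1+\cN_*)\qquad\text{for every regular }\rho.
\end{equation}
If $\rho$ has zero mean, write $\rho=\alpha+\beta+(T_*-I)\gamma$ by (a). We have
$$e^{-i\xi\chi^s}\alpha+e^{-i\xi\chi^u}\beta+(T_\xi-I)\gamma\sim0,$$
and the left side differs from $\rho$ by $\xi$ times a regular family. Hence
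\begin{equation}\label{Zero}
\cN(\rho)\le C(1+|\xi|\cN_*)\qquad\text{for every regular }\rho\text{ of zero mean}.
\end{equation}
It remains to show that $|\xi|\cN_*\le C$.

\smallskip
{\bf Step 5: The map.} By \eqref{Edge} and Lemma \ref{LmGraph}(b), all $\pi_\fa$ belonging to one scatterer are equivalent. Take three pairwise neighboring scatterers, and follow cycles of lengths two and three. This gives $\pi_\fa\sim e^{2i\xi}\pi_\fa$ and $\pi_\fa\sim e^{3i\xi}\pi_\fa$, so $(e^{i\xi}-1)\pi_\fa\sim0$. Every wide chamber is a bounded number of steps from such a triple. Lemma \ref{LmMart} now gives $|\xi|\cN_*\le C$.

\smallskip
{\bf Step 6: The flow.} For $e\in\Z^2$ define the currents
$$j^e_z=\one_{X_z}\cdot\one_{X_{z+e}}\circ T-\one_{X_{z+e}}\cdot\one_{X_z}\circ T.$$
They are regular and vanish for large $|e|$. By time reversal they have zero mean. For any function $\psi$ on $\Z^2$,
\begin{equation}\label{Current}
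\psi\circ T-\psi=\frac12\sum_e\sum_z(\psi(z+e)-\psi(z))\,j^e_z.
\end{equation}
Let $\gamma_z=\one_{B(z,R)}$. Since $T_\xi(e^{-i\xi\tau}\gamma\circ T)=\gamma$, we have
$$(1-e^{-i\xi\tau})\,\gamma\circ T\sim\gamma\circ T-\gamma.$$
By \eqref{Current}, the right side is a sum of $O(R)$ shifted families of currents. For any choice of $\fa(z)$, the left side equals
$$i\xi m_z\pi_{\fa(z)}+\xi\rho'_z+\xi^2\rho''_z,\qquad m_z=\mu(\tau\cdot\gamma_z\circ T)\ge cR^2.$$
Here $\rho'$ and $\rho''$ are regular, with constants depending on $R$, and $\rho'$ has zero mean. By \eqref{All} and \eqref{Zero},
$$cR^2|\xi|\cN_*\le C_R+(CR+C_R|\xi|)(1+|\xi|\cN_*).$$
Choose first $R$ large and then $\xi_1$ small. Then $|\xi|\cN_*\le C$ for $|\xi|\le\xi_1$. The other values of $\xi$ were covered in Step 2. \qed

\subsection{Verifying (N1)}
For the map, (N1) follows from \eqref{Current}, Proposition \ref{PrKey}(a) and Lemma \ref{LmMart}. For the flow, let $y=G^{\chi(x)+u}x$. The cells visited by $G^sy$ for $0\le s\le t$ are among those of $T^kx$, $0\le k\le Ct$. So (N1) for the flow follows from (N1) for the map.

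\subsection{The energy estimate}
For the flow, let $\kappa$ be a positive Schwartz function of integral one whose Fourier transform is supported in some $[-\Xi,\Xi]$. Rescaling $\kappa$ gives an approximate identity. For the map, let $\kappa$ be the unit mass at $0$. For a function $F$ on $Y$ put
$$[F]_s(x)=\int\kappa(u)F(G^{u-s}x)\,du,\qquad x\in X.$$

\begin{lemma}\label{LmEnergy}
Let the functions $\rho_z$ be uniformly bounded, uniformly Lipschitz on each cylinder, and supported in $B(z,C)$. Let $|f|\le C\one_{B(z_0,C)}$. If $\mu(\rho_z)=0$ for all $z$, then
$$\int_{3t/2}^\infty\sum_z|\mu(\rho_z[f]_s)|^2\,ds\le C(E(t)+t^{-2}),\qquad t\ge1.$$
For the flow, the same bound holds with $\partial_s[f]_s$ in place of $[f]_s$, without the assumption of zero mean.
\end{lemma}

\begin{proof}
We first show that for every $F\in L^2(Y)$,
\begin{equation}\label{Kato}
\int_\T\sum_z|\mu(\rho_z[F]_s)|^2\,ds\le C\|F\|_2^2.
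\end{equation}
Take finitely many smooth compactly supported functions $c_z(s)$, and put
$$\Psi(x,u)=\sum_z\rho_z(x)\int c_z(s)\kappa(u+s)\,ds.$$
Then $\sum_z\int c_z(s)\mu(\rho_z[F]_s)\,ds=\int\iota\Psi\cdot F\,d\lambda$. So it suffices to bound $\|\iota\Psi\|_2$.

Let $\mathcal D\Psi(x,u)=\Psi(T^{-1}x,u+\tau(T^{-1}x))$. On the fundamental domain $\{0\le u<\tau\}$ we have $\iota\Psi=\sum_{k\in\Z}\mathcal D^k\Psi$, and the series converges in $L^2$. Splitting $X\times\T$ into translates of this domain gives
$$\|\iota\Psi\|_2^2\le\liminf_{n\to\infty}\frac1n\Big\|\sum_{k=0}^{n-1}\mathcal D^k\Psi\Big\|^2_{L^2(X\times\T)}.$$
The Fourier transform in $u$ turns $\mathcal D$ into $T_\xi$, and $\Psi$ into $\hat\kappa(\xi)\sum_z\hat c_z(-\xi)\rho_z$. By Plancherel's theorem and Proposition \ref{PrKey}(b), the right side is at most $C\sum_z\|c_z\|_2^2$. This proves \eqref{Kato}.

Apply \eqref{Kato} to $F=G^{-t}_*P_tf$, for which $\|F\|_2^2\le CE(t)$. To estimate the contribution of $f-F$, let $\rho=\sum_zc_z\rho_z$ with $|c_z|\le1$, and let $\Theta=\iota(\rho\otimes\kappa)$. Then
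$$\mu(\rho[f-F]_s)=\int\Theta\circ G^{s-t}\cdot(I-\E)G^t_*f\,d\lambda.$$
On an atom of $\cF$, the function $\Theta\circ G^k$ equals
$$\sum_n\rho(T^nx)\,\kappa(k+u+\chi(x)-\tau_n(x)),$$
where $x$ runs over a stable leaf. The terms with $n\ge ck$ oscillate by $O(\Lambda^{-n})$. The others add up to $O(k^{-10})$, since $\kappa$ decays rapidly. Hence $\sum_z|\mu(\rho_z[f-F]_s)|\le C(s-t)^{-10}$, which proves the first claim.

For the second, replace $\kappa$ by $\kappa'$. This multiplies $\hat\kappa$ by $i\xi$, and we use the bound $|\xi|\cN(\rho)\le C$.
\end{proof}

For $f$ as in the lemma, define
\begin{equation}\label{DefA}
a_s(z)=\mu(X_z)^{-1}\int_{X_z}[f]_s\,d\mu.
\end{equation}
We have $\|a_s\|_1\le C\|f\|_1$. Lemma \ref{LmEnergy}, applied to differences of the normalized indicators of adjacent cells, shows that $a_s$ is a profile.

\section{Conditions (N2) and (N3)}\label{ScN23}

\subsection{Verifying (N2)}
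Fix $z_0$. For $n\ge0$ let $t_n=V(\tau_n\circ T^{-n})$. This differs from $\tau_n\circ T^{-n}$ by a bounded amount. For integers $j\ge0$ put
$$\sF_j(x)=\#\{n\ge0:T^{-n}x\in X_{z_0},\ j\le t_n(x)<j+1\}.$$
These functions are uniformly bounded and constant on unstable leaves. They vanish outside $B(z_0,C(j+1))$ and satisfy $\mu(\sF_j)\le C$. For $k\ge1$ and $j\ge Ck$,
\begin{equation}\label{Rec}
\sF_j\le\sum_{|j'-j|\le Ck}T_*^k\sF_{j'}.
\end{equation}
For $\bn=(z,j)$ put
$$m(\bn)=\int_{X_z}\sF_j\,d\mu,\qquad Z(\bn)=\int_{X_z}\sF_j\,\zeta^u\,d\mu.$$

By \eqref{Rec} and (F4),
$$Z(\bn)\le C\sum_{|\bn'-\bn|\le Ck}\big(\theta^kZ(\bn')+m(\bn')\big).$$
Fix $k$ so large that the coefficients of the terms $Z(\bn')$ add up to at most $1/2$. Iterate $cj$ times, and then use $Z\le C$, which follows from \eqref{Short}. We obtain
\begin{equation}\label{ZBound}
Z(\bn)\le C\sum_{\bn'}\theta^{|\bn-\bn'|}m(\bn')+C\theta^j.
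\end{equation}
In particular,
\begin{equation}\label{ZSum}
\int_X\sF_j\,\zeta^u\,d\mu\le C.
\end{equation}

Let $W\subset X_z$ be a stable leaf. By \eqref{Rec}, (F1), (F2) and \eqref{Trace},
$$\int_W\sF_j\,dl\le C\sum_{|j'-j|\le C}\int_{T^{-1}W}\sF_{j'}\cos\phi\,dl\le C\sum_{|\bn'-\bn|\le C}Z(\bn').$$
By (F3), $S\sF_j$ is at most $C\zeta^s$ times the last sum. Now use \eqref{Rec} again, together with $ST_*^k=ST_*^kS$ and (F4). For $1\le k\le cj$ we get, on $X_z$,
$$S\sF_j\le C(\theta^k\zeta^s+1)\sum_{|\bn'-\bn|\le Ck}Z(\bn').$$
At each point take the least $k\ge1$ with $\theta^k\zeta^s\le1$. By \eqref{Short}, this number exceeds $k'$ on a subset of $X_z$ of measure $O(\theta^{k'})$. Where it exceeds $cj$, use the bound $\sF_j\le C$. Squaring, summing over $z$ and using \eqref{ZBound}, we arrive at
\begin{equation}\label{SF}
\|S\sF_j\|_2^2\le C\sum_{z,j'}\theta^{|j-j'|}m(z,j')^2+C\theta^j.
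\end{equation}

For large $t$,
$$P_t\one_{Y_{z_0}}(G^{\chi(x)+u}x)\le\sum_{|j-t|\le C}S\sF_j(x).$$
On the other hand, let $a_s$ be the profile \eqref{DefA} of $f=\one_{Y_{z_0}}$. Each visit counted by $\sF_j$ corresponds to a time interval of definite length spent in $Y_{z_0}$. Since $\kappa$ is positive, $m(z,j)\le Ca_s(z)$ for $j\le s<j+1$. So \eqref{SF} implies (N2).

\subsection{Verifying (N3)}
Let $f=\iota f_0\in\bbL$, and define $\sF_j$ with $z_0=z_f$. Put
$$F_t(x)=f(G^{-t}x)=\sum_nf_0\big(T^{-n}x,\tau_n(T^{-n}x)-t\big),\qquad F_t^*=\sum_{|j-t|\le C}\sF_j.$$
For large $t$ we have $|F_t|\le CF_t^*$. Also, $F_t$ is Lipschitz on each unstable leaf, with constant $CF^*_t$.

Let $H$ be $\cF$-measurable, bounded by $1$, and supported in $B(z_f,R)$. Let $h_u(x)=H(G^ux)$ if $0\le u-\chi(x)<\tau^+(x)$, and $h_u(x)=0$ otherwise. Then
\begin{equation}\label{Pair}
\int P_tf\cdot H\,d\lambda=\int_{|u|\le C}\mu(F_{t-u}h_u)\,du.
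\end{equation}
We modify the right side in three steps. The first is not needed for the map.

\smallskip
{\bf Step 1: Smoothing in time.} Replace $h_u$ by its average over a time window of length $\eta$. This changes \eqref{Pair} by $O(\eta)$, because $\|f-G^v_*f\|_1\le C|v|$. The original $h_u(x)$ depends only on $W^s(x)$ and $u-\chi(x)$. So the new $h_u$ is $C_\eta$-Lipschitz on stable leaves, as it already is for the map. Also choose $\kappa$ so concentrated that $\|f-\int\kappa(v)G^v_*f\,dv\|_1\le\eta$ for all $f\in\bbL$.

\smallskip
{\bf Step 2: Smoothing in space.} Extend $h_u$ by zero to $|\phi|>\pi/2$. We claim that for small $w\in\R^2$ and large $s$,
\begin{equation}\label{Shift}
\big|V\big(F_s\cdot(h_u-h_u(\cdot+w))\big)\big|\le C_\eta|w|^{1/3}\zeta^uF^*_s.
\end{equation}
This is trivial on an unstable leaf $W$ with $|W|\le C|w|$. On a longer leaf, (F4) shows that the stable holonomy $\mathbf h$ matches $W$ with the unstable curve $W+w$, apart from subsets of length $O(|w|)$. It moves points by $O(|w|)$, and by (F5) its Jacobian is $1+O(|w|^{1/3})$. The values of $h_u$ at $x$ and $\mathbf hx$ differ by at most $C_\eta|w|$. By (F3), the product of $F_s$ and the conditional density differs by $O(|w|^{1/3}\zeta^uF_s^*)$ between $x$ and $\mathbf hx-w$. Changing variables gives \eqref{Shift}.

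Let $\varphi$ be a smooth probability density supported in $\{|w|\le\delta\}$. Replace $h_u$ in \eqref{Pair} by $\int\varphi(w)h_u(\cdot+w)\,dw$. By \eqref{Shift} and \eqref{ZSum}, the error is at most $\eta$ if $\delta$ is small. By the choice of $\kappa$, we may then replace $F_{t-u}$ by $[f]_{t-u}$, with an error $O(\eta)$. Writing $\rho_y=\varphi(y-\cdot)$, we have turned \eqref{Pair} into
\begin{equation}\label{Pair2}
\int_{|u|\le C}\int_Xh_u(y)\,\mu(\rho_y[f]_{t-u})\,dy\,du.
\end{equation}

\smallskip
{\bf Step 3: Replacing by cell averages.} Let $a_s$ be the profile \eqref{DefA} of $f$. Put
$$\epsilon_t(z)=\int_{|u|\le C}\int_{X_z}\big|\mu(\rho_y[f]_{t-u})-\mu(\rho_y)a_t(z)\big|\,dy\,du.$$
Apply the first part of Lemma \ref{LmEnergy} to the functions $\rho_y-\mu(\rho_y)\one_{X_z}/\mu(X_z)$. The bound is uniform over all choices of $y=y(z)\in X_z$, so it survives integration in $y$. For the flow, apply the second part to $\partial_sa_s$, which controls $a_{t-u}-a_t$. We obtain
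$$\int_{2t}^\infty\|\epsilon_s\|_2^2\,ds\le C_\eta(E(t)+t^{-2}).$$

Replacing $\mu(\rho_y[f]_{t-u})$ by $\mu(\rho_y)a_t(z(y))$ changes \eqref{Pair2} by at most
$$\sum_{|z-z_f|\le R}\epsilon_t(z)\le CR\|\epsilon_t\|_2.$$
Finally, $\mu(\rho_y)$ differs from the density of $\mu$ at $y$ by $O(\delta)$. So the resulting expression is $\int a_tH\,d\lambda+O(\delta\|a_t\|_1)$, and the error is at most $\eta$ if $\delta$ is small. Taking the supremum over $H$ gives
$$\|(P_tf-a_t)\one_{B(z_f,R)}\|_1\le C\eta+CR\|\epsilon_t\|_2.$$
Since $\eta$ is arbitrary, this is (N3). The proof of Theorem \ref{ThMain} is complete.

\section{Conclusions}\label{ScConcl}

For finite horizon Lorentz gases, global mixing requires neither a periodic approximation nor a limit theorem for the position of the particle. Uniform hyperbolic estimates and time reversibility are enough. They show that the distribution of the particle is spread over distances of order $\sqrt t$ and is nearly flat on smaller scales. This is all that a global observable detects.

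We do not prove a central limit theorem. For a general configuration the scatterers may look different at different scales, so none should be expected. For stationary ergodic configurations the question is open, and Proposition \ref{PrKey} and Lemma \ref{LmSlow} may be useful for it.

Our theorem does not cover infinite horizon or higher dimensions. Nor does it cover the thermostatted gas, the Galton board and the pingpong models of \cite{DN}, or the large localized perturbations for which that paper proves global global mixing.

\end{document}
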